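\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\sM{\mathsf{M}}
\def\e{\varepsilon}
\def\wto{\rightharpoonup}
\def\Var{\mathrm{Var}}
\def\loc{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}

\title{The Ginzburg--Landau model out of equilibrium: Malliavin derivatives and Gaussian fluctuations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conservative Ginzburg--Landau dynamics on the discrete torus of side $N$, in any dimension $d\geq1$, started far from equilibrium. The interaction has finite range and is uniformly convex, and detailed balance is not required. We show that the first Malliavin derivative of the density fluctuation field is asymptotically given by the propagator of the linearized hydrodynamic equation. For independent initial spins, the second derivative has operator norm $O(N^{-d/2+\e})$ in every $L^p$.

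Two consequences follow. The first is the \emph{non-equilibrium central limit theorem} predicted by fluctuating hydrodynamics, which Chang and Yau proved in 1992 for the one-dimensional reversible model. For independent initial spins, the \emph{second-order Gaussian Poincar\'e inequality} also yields the rate $N^{-d/2+\e}$ in total variation.

The second concerns the steady state when the temperature of the noise depends on the lattice direction. This state is not explicit. We compute its large-scale covariance and confirm the long-range correlations predicted by Garrido, Lebowitz, Maes and Spohn and by Grinstein, Lee and Sachdev.
\end{abstract}

\section{Introduction}

A hydrodynamic limit is a law of large numbers: the conserved density of a large stochastic system follows a deterministic partial differential equation. The theory of \emph{fluctuating hydrodynamics} predicts the matching central limit theorem. The deviations should solve the linearization of that equation, driven by a conservative white noise; see \cite{Spohn}. For systems started in equilibrium this is known in great generality, thanks to the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. Out of equilibrium it is a long-standing problem; see \cite[Chapter 11]{KL} and \cite{JM}. For the Ginzburg--Landau model, on which the entropy method was developed \cite{GPV}, Chang and Yau \cite{CY} solved the problem in dimension one. To our knowledge, the case $d\geq2$ has remained open.

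We approach this question with an idea from the study of stochastic partial differential equations. Balan, Nualart, Quer-Sardanyons and Zheng \cite{BNQZ} considered the hyperbolic Anderson model with a noise colored in time, where martingale arguments are unavailable. They bounded the first two Malliavin derivatives of the solution by means of the deterministic propagator, and inserted these bounds in a second-order Poincar\'e inequality. See \cite{DGRZ} for an earlier use of that inequality and \cite{BS,PY} for recent related work. This scheme needs no information on invariant measures, which makes it well suited to systems out of equilibrium.

\medskip

Let $\T_N=(\Z/N\Z)^d$ and $\T^d=(\R/\Z)^d$. Functions on $\T_N$ are viewed as periodic functions on $\Z^d$. Put $\nabla_ig(x)=g(x+e_i)-g(x)$, $\nabla_i^*g(x)=g(x-e_i)-g(x)$ and $\Delta=-\sum_i\nabla_i^*\nabla_i$. Our model is
\begin{equation}\label{GL}
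d\phi(s,x)=\Delta\mu(\phi(s))(x)\,ds+\sum_{i=1}^d\sqrt{2T_i}\,\nabla_i^*dB^i(s,x),\qquad x\in\T_N.
\end{equation}
Here $T_1,\dots,T_d>0$, and the $B^i(\cdot,x)$ are independent Brownian motions, independent of $\phi(0)$. The chemical potential is local:
\[
\mu(\phi)(x)=m\big((\phi(x+y))_{y\in\Lambda}\big),
\]
where $\Lambda\subset\Z^d$ is a finite cube centered at the origin. We write $\mu'(\phi)$ for the Jacobian matrix of $\mu$ and make the following assumptions.

\begin{itemize}
\item[{\bf(H1)}] The function $m$ is $C^2$, with bounded first and second derivatives. There is $c_0>0$ such that $\langle g,\mu'(\phi)g\rangle\geq c_0\|g\|^2$ for all $\phi\in\R^{\Z^d}$ and $g\in\ell^2(\Z^d)$.

\item[{\bf(H2)}] The initial law satisfies $\Var\, G(\phi(0))\leq C\,\bE\sum_x|\partial_xG(\phi(0))|^2$ for $G\in C^1(\R^{\T_N})$, with $C$ independent of $N$. The functions $y\mapsto\bE\phi(0,\lfloor Ny\rfloor)$ converge in $L^2(\T^d)$ to a profile $\rho_0$.
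\end{itemize}
For rates of convergence we use a special case of {\bf(H2)}.
\begin{itemize}
\item[{\bf(H3)}] $\phi(0,x)=q(x/N,\eta_x)$, where the $\eta_x$ are independent standard Gaussians. The function $q$ is continuous on $\T^d\times\R$ and $C^2$ in $\eta$, with $|\partial_\eta q|\leq C$ and $|\partial_\eta^2q|\leq C(1+|\eta|)$. We then put $\sigma_0^2(y)=\Var\,q(y,\eta_0)$.
\end{itemize}

\begin{remark}\label{rem:ex}
(i) The classical model has $\mu(\phi)(x)=V'(\phi(x))$ and $T_i\equiv T$. Hypothesis {\bf(H1)} holds if $V\in C^3$, $c_0\leq V''\leq C$ and $|V'''|\leq C$. The products of the measures $\nu_\gamma(dr)\propto e^{-(V(r)-\gamma r)/T}dr$, with $\gamma\in\R$, are invariant.

(ii) In that model, the local equilibrium $\bigotimes_x\nu_{\gamma(x/N)}$ with continuous $\gamma$ satisfies {\bf(H3)}. Indeed, let $q(y,\cdot)$ be the increasing map that sends $N(0,1)$ to $\nu_{\gamma(y)}$. Its derivative is bounded by Caffarelli's contraction theorem \cite{Caf}, and the change of variables formula gives $q''=q'\,(q'(V'(q)-\gamma)/T-\eta)$. Deterministic continuous profiles also satisfy {\bf(H3)}.

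(iii) Hypothesis {\bf(H1)} covers the gradients of uniformly convex finite-range Hamiltonians with bounded second and third derivatives. In general the dynamics then has no comparison principle and no product invariant measure. We also allow $\mu$ not to be a gradient and the $T_i$ to differ. In these cases the invariant measures are in general unknown.
\end{remark}

In Section \ref{sec23} we construct, for each $c\in\R$, a space-time stationary solution $\chi^c$ of \eqref{GL} on $\Z^d$ with mean $c$. The function
\[
\Phi(c)=\bE\,\mu(\chi^c(0))(0)
\]
is $C^1$, and $\Phi'$ lies between two positive constants. In the classical model, $\Phi$ is the inverse of $\gamma\mapsto\int r\,\nu_\gamma(dr)$; see Remark \ref{rem:Phi}. The hydrodynamic equation is
\begin{equation}\label{hydro}
\partial_s\rho=\Delta\Phi(\rho),\qquad\rho(0)=\rho_0 .
\end{equation}
It has a unique weak solution in $L^2([0,t]\times\T^d)$ for each $t>0$. The propagator of its linearization is defined by $P_{s,t}f=\bar u(s)$, where $\bar u$ is the unique solution of
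\begin{equation}\label{back}
\partial_s\bar u+\Phi'(\rho)\Delta\bar u=0,\qquad\bar u(t)=f,\qquad\partial_s\bar u,\ \Delta\bar u\in L^2([0,t]\times\T^d).
\end{equation}
Existence and uniqueness for both equations are checked in Section \ref{sec33}.

\medskip

\noindent\textbf{Notation.} (1) We write $a\lesssim b$ if $a\leq Cb$ with $C$ deterministic and independent of $N$. Small positive constants are denoted by $c_1$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, while $\|\cdot\|$ denotes an $L^2$ or $\ell^2$ norm in space or space-time.

\noindent(2) For a function $g$ on $\R\times\T_N$ we put $g_N(s,y)=g(N^2s,\lfloor Ny\rfloor)$. On such functions, $\nabla_{N,i}=N\nabla_i$ and $\Delta_N=N^2\Delta$ act as finite differences. For $f\in L^2(\T^d)$, $\Pi_Nf(x)$ is the average of $f$ over $N^{-1}(x+[0,1)^d)$.

\noindent(3) The \emph{fluctuation field} is
\[
Y^N_t(f)=N^{d/2}\int_{\T^d}f(y)\big[\phi_N(t,y)-\bE\phi_N(t,y)\big]dy .
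\]
For $F_N=Y^N_t(f)$, let $D^i_{s,x}F_N$ be the Malliavin derivative with respect to $B^i(\cdot,x)$. We rescale the derivatives of $F_N$ isometrically:
\[
\cD^0_N(y)=N^{d/2}\frac{\partial F_N}{\partial\phi(0,\lfloor Ny\rfloor)},\qquad
\cD^i_N(s,y)=N^{d/2+1}D^i_{N^2s,\lfloor Ny\rfloor}F_N .
\]
Under {\bf(H3)}, $D$ denotes the Malliavin derivative with respect to the pair $(\eta,B)$. It takes values in $\cH=\ell^2(\T_N)\oplus L^2(\R_+\times\T_N)^d$.

\medskip

Our first result describes these derivatives.

\begin{theorem}\label{MR1}
Let $d\geq1$ and assume {\bf(H1)} and {\bf(H2)}. Fix $t>0$ and $f\in C^\infty(\T^d)$, and let $F_N=Y_t^N(f)$.

\smallskip
{\rm(1)} Almost surely $\|\cD^0_N\|^2+\sum_i\int_0^t\|\cD_N^i(s)\|^2ds\lesssim1$. Moreover,
\begin{equation}\label{D1}
\lim_{N\to\infty}\bE\Big[\|\cD^0_N-P_{0,t}f\|^2+\sum_{i=1}^d\int_0^t\big\|\cD^i_N(s)-\sqrt{2T_i}\,\partial_iP_{s,t}f\big\|^2ds\Big]=0 .
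\end{equation}

{\rm(2)} If {\bf(H3)} holds, then $\|DF_N\|_\cH\lesssim1$ and, for all $\e>0$ and $p\in[1,\infty)$,
\begin{equation}\label{D2}
\big\|\,\|D^2F_N\|_{\rm op}\big\|_p\lesssim N^{-d/2+\e}.
\end{equation}
\end{theorem}

The next two subsections present its applications.

\subsection{Gaussian fluctuation out of equilibrium}

For reversible Ginzburg--Landau models, the hydrodynamic limit is due to Fritz \cite{Fritz} and to Guo, Papanicolaou and Varadhan \cite{GPV}; see \cite{Rez} for finite-range interactions. Equilibrium fluctuations are treated in \cite{Spohn,Zhu}. Out of equilibrium, central limit theorems in all dimensions are available for models whose correlation functions obey closed equations, such as symmetric exclusion \cite{Rav}. For nonlinear models, the arguments known to us rest on entropy estimates and impose a restriction on the dimension. The theorem of Chang and Yau \cite{CY} concerns $d=1$. Jara and Menezes \cite{JM} sharpened the relative entropy method and reached $d\leq3$ for weakly asymmetric exclusion. Both works compare the law of the process with explicit product measures.

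The following theorem holds in every dimension and uses no reference measure. Under {\bf(H2)} we have $\|Y_0^N(f)\|_2\lesssim\|f\|$, so any limit of the initial field extends to test functions in $L^2(\T^d)$.

\begin{theorem}\label{MR2}
Let $d\geq1$ and assume {\bf(H1)}.

\smallskip
{\rm(1)} Suppose that {\bf(H2)} holds and that $(Y_0^N(f))_{f\in C^\infty(\T^d)}$ converges in finite-dimensional distributions to a field $Y_0$. Then, for $\alpha>2+d/2$, the process $Y^N$ converges in law in $C(\R_+;H^{-\alpha}(\T^d))$ to the solution of
\[
\partial_tY=\Delta\big(\Phi'(\rho)Y\big)-\sum_{i=1}^d\sqrt{2T_i}\,\partial_i\dot W^i .
\]
Here the $\dot W^i$ are independent space-time white noises, independent of $Y_0$, and the solution is
\begin{equation}\label{OU}
Y_t(f)=Y_0(P_{0,t}f)+\sum_{i=1}^d\sqrt{2T_i}\int_0^t\!\int_{\T^d}\partial_iP_{s,t}f(y)\,W^i(ds,dy).
\end{equation}

{\rm(2)} Suppose that {\bf(H3)} holds. Then {\rm(1)} applies, and $Y_0$ is a Gaussian white noise with intensity $\sigma_0^2$. For $t>0$ and non-constant $f\in C^\infty(\T^d)$,
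\begin{equation}\label{var}
\sigma_N^2:=\Var\,Y_t^N(f)\longrightarrow\|\sigma_0P_{0,t}f\|^2+2\sum_{i=1}^dT_i\int_0^t\|\partial_iP_{s,t}f\|^2ds>0 .
\end{equation}
Moreover, with $Z\sim N(0,1)$, for every $\e>0$ and all large $N$,
\begin{equation}\label{TV}
d_{\rm TV}\big(Y_t^N(f)/\sigma_N,Z\big)\lesssim N^{-d/2+\e}.
\end{equation}
\end{theorem}

\begin{remark}
(i) The exponent $d/2$ is that of the Berry--Esseen theorem for $N^d$ independent summands. We know of no earlier rate for this model out of equilibrium, even for $d=1$.

(ii) The time is arbitrary, and neither the nonlinearity nor the oscillation of $\rho_0$ has to be small. In part (1), $\rho_0$ may be discontinuous.

(iii) The field is centered at its exact mean. We claim no rate for the convergence of $\bE\phi_N$ to $\rho$, nor for \eqref{var}. Uniform convexity and the additive form of the noise are essential to our proof.
\end{remark}

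The bound \eqref{TV} comes from Theorem \ref{MR1} and the following extension of Chatterjee's inequality \cite{Cha}.

\begin{proposition}[Theorem 1.1 in \cite{NPR}]\label{2ndP}
Let $F\in\mathbb D^{2,4}$ be centered, with variance $\sigma^2>0$ and an absolutely continuous law. Then
\[
d_{\rm TV}(F/\sigma,Z)\leq\frac{\sqrt{10}}{\sigma^2}\,\big\|\,\|D^2F\|_{\rm op}\big\|_4\,\big\|\,\|DF\|_\cH\big\|_4 .
\]
\end{proposition}

We now explain the proof of Theorem \ref{MR1}. In \cite{BNQZ} the derivatives are read from an explicit chaos expansion, which is not available here. Instead, $DF_N$ is the discrete gradient of the solution $u$ of a backward linear equation with random coefficients $\mu'(\phi)$. An energy estimate controls \emph{two} space derivatives of $u$, one more than $DF_N$ involves. Weak convergence of $u$, which is a homogenization statement at the level of the law of large numbers, therefore gives strong convergence of $DF_N$. This takes the place of the Boltzmann--Gibbs principle. The second derivative is controlled by the supremum of $|\Delta u|$, which we bound by applying the same homogenization statement on all mesoscopic scales.

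Several ingredients come from elsewhere. Fritz \cite{Fritz} used parabolic estimates for the linearized dynamics to prove the law of large numbers. The link between equilibrium fluctuations and homogenization appears in \cite{NS,GOS}. Langevin dynamics are treated as nonlinear homogenization problems in \cite{CDS,AD}, and the interplay of linearization and large-scale regularity is developed in \cite{AFK}. Second-order Poincar\'e inequalities were used in homogenization in \cite{Nolen}. Our reduction to a contraction is the classical device of Cordes and Campanato. Lemma \ref{lem:cc} is a form of the compensated compactness of Murat and Tartar \cite{Murat}, and the blow-up arguments follow \cite{AL,Simon}.

\subsection{Long-range correlations in the steady state}

Garrido, Lebowitz, Maes and Spohn \cite{GLMS} and Grinstein, Lee and Sachdev \cite{GLS} argued that anisotropic conservative dynamics without detailed balance generically have long-range stationary correlations, even far from any critical point. Their arguments rely on linearized equations and perturbation theory. Equation \eqref{GL} with unequal $T_i$ is a basic example. The predicted signature is a structure factor whose limit at zero frequency depends on the direction.

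\begin{theorem}\label{MR3}
Assume {\bf(H1)} and fix $c\in\R$. Equation \eqref{GL} has a unique invariant probability measure $\pi_N$ on $\{\sum_x\phi(x)=cN^d\}$. For $f\in C^\infty(\T^d)$, the variable $Y^N_0(f)$ under $\pi_N$ converges in law, with convergence of variances, to a centered Gaussian variable with variance
\begin{equation}\label{SF}
\sum_{k\in\Z^d\setminus\{0\}}\frac{T_1k_1^2+\dots+T_dk_d^2}{\Phi'(c)\,|k|^2}\,|\cF f(k)|^2 ,
\end{equation}
where $\cF f(k)$ are the Fourier coefficients of $f$. In particular, if the $T_i$ are not all equal, there are no $g\in\ell^1(\Z^d)$ and constants $a_N$ such that
\[
\big|{\rm Cov}_{\pi_N}(\phi(0),\phi(x))-a_N\big|\leq g(x)\quad\text{for all $N$ and all $x\in(-N/2,N/2]^d\cap\Z^d$.}
\]
\end{theorem}

The constants $a_N$ allow for the uniform correlation created by fixing the total mass.

\medskip

Section \ref{sec2} collects preliminary results. Theorems \ref{MR1}, \ref{MR2} and \ref{MR3} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}. Two deterministic lemmas are proved in the Appendix.

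\section{Preliminary results}\label{sec2}

\subsection{Basic Malliavin calculus}

We refer to \cite{Nualart} for the definitions. The Gaussian Poincar\'e inequality states that $\Var\,G\leq\bE\|DG\|^2$. It tensorizes with the inequality in {\bf(H2)}. Thus a differentiable function $G$ of $(\phi(0),B)$ satisfies
\begin{equation}\label{PI}
\Var\,G\lesssim\bE\,\Gamma(G),\qquad\Gamma(G):=\sum_x\Big|\frac{\partial G}{\partial\phi(0,x)}\Big|^2+\sum_{i,x}\int_0^\infty|D^i_{s,x}G|^2ds .
\end{equation}
If $\Gamma(G)\leq L^2$ for a constant $L$, then \eqref{PI} applied to $(G-\bE G)^2$ gives $\|G-\bE G\|_4\lesssim L$.

We also use Gaussian concentration \cite[Section 4.5]{Bog}. If a shift of the noise by any Cameron--Martin vector $h$ changes $G$ by at most $L\|h\|$, then
\begin{equation}\label{conc}
\bP(|G-\bE G|>\delta)\leq2e^{-c_1\delta^2/L^2}.
\end{equation}

For fixed $N$, the solution of \eqref{GL} on a bounded time interval is a $C^2$ function of $\phi(0)$ and of the path $B$, with bounded first and second derivatives. In particular $F_N\in\mathbb D^{2,4}$ under {\bf(H3)}. Put $\tau=N^2t$ and let $u$ solve the linear system
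\begin{equation}\label{ueq}
\partial_su+\mu'(\phi(s))^\top\Delta u=0\quad(s\leq\tau),\qquad u(\tau)=\Pi_Nf .
\end{equation}
If $\partial_sw=\Delta\mu'(\phi)w+g$, then differentiating $\langle u,w\rangle$ gives
\begin{equation}\label{dual}
\langle\Pi_Nf,w(\tau)\rangle=\langle u(0),w(0)\rangle+\int_0^\tau\langle u,g\rangle\,ds .
\end{equation}
Up to a constant, $F_N=N^{-d/2}\langle\Pi_Nf,\phi(\tau)\rangle$. Applying \eqref{dual} to the first variation of $\phi$, we obtain
\begin{equation}\label{Du}
\cD^0_N=u_N(0),\qquad\cD_N^i(s)=\sqrt{2T_i}\,\nabla_{N,i}u_N(s)\quad(s\leq t).
\end{equation}

\subsection{Inequalities}

By {\bf(H1)}, the norm of $\mu'(\phi)$ on $\ell^2(\Z^d)$ is at most some $C_0>c_0$. With $a=C_0^2/c_0$ we have
\[
\|g-a^{-1}\mu'(\phi)g\|\leq\kappa\|g\|,\qquad\kappa:=(1-c_0^2/C_0^2)^{1/2}<1 .
\]
A linear change of time replaces $(\mu,T_i,\Phi)$ by $(\mu/a,T_i/a,\Phi/a)$. Adding a constant to $\mu$ does not affect \eqref{GL}. Hence we assume \emph{from now on} that
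\[
\mu(\phi)=\phi-b(\phi),\qquad b(0)=0,\qquad\|b'(\phi)\|_{\ell^2\to\ell^2}\leq\kappa .
\]

Call a matrix $\sM=(\sM_{xy})_{x,y\in\Z^d}$ \emph{admissible} if $\sM_{xy}=0$ for $x-y\notin\Lambda$ and $\|\sM\|_{\ell^2\to\ell^2}\leq\kappa$. This class is stable under transposition, averaging and entrywise limits. Let $\cK$ be the set of translation-covariant $C^1$ maps with range $\Lambda$ that vanish at $0$ and have admissible Jacobians. Then $b\in\cK$, and every $\tilde b\in\cK$ satisfies
\begin{equation}\label{mvt}
\tilde b(\phi)-\tilde b(\phi')=\sM(\phi-\phi'),\quad\text{where }\sM=\int_0^1\tilde b'(\phi'+\vartheta(\phi-\phi'))\,d\vartheta\text{ is admissible.}
\end{equation}
Put $|g|_*(x)=\sum_{y\in\Lambda}|g(x+y)|$. If $\sM$ is admissible and $|\zeta(x)-\zeta(y)|\leq\delta$ for $x-y\in\Lambda$, then
\begin{equation}\label{comm}
|\sM g|\leq|g|_*,\qquad|\zeta\,\sM g-\sM(\zeta g)|\leq\delta|g|_* .
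\end{equation}
The bound $\|\sM g\|\leq\kappa\|g\|$ also holds in $\ell^2(\T_N)$ when $\sM$ and $g$ are periodic, and in $L^2(\Omega)$ when they are jointly stationary. To see this, apply it to $g\mathbf 1_{[-L,L]^d}$, divide by the volume and let $L\to\infty$.

For $r\in[1,\infty]$, define
\[
\cG_rg(s)=-\int_0^\infty e^{-s'/r^2}\Delta e^{s'\Delta}g(s-s')\,ds',\qquad\text{so that}\quad(r^{-2}+\partial_s-\Delta)\cG_rg=-\Delta g,
\]
and write $\cG=\cG_\infty$. Let $\lambda(p)\geq0$ be the symbol of $-\Delta$. The space-time symbol of $\cG_r$ is $\lambda(p)/(r^{-2}+i\omega+\lambda(p))$, understood as $0$ when $\lambda(p)=0$. Hence
\begin{equation}\label{G1}
\|\cG_r\|_{L^2\to L^2}\leq1 .
\end{equation}
Since $\cG_r$ is causal, the same holds on every time half-line $(-\infty,s]$.

Let $\psi$ solve \eqref{GL} with $b=0$, with the same noise and initial condition as $\phi$. Extend both by $0$ to negative times. Then
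\begin{equation}\label{mild}
\phi=\psi+\cG b(\phi),\qquad\text{hence}\qquad\|\phi\|_{L^2([0,s]\times\T_N)}\leq(1-\kappa)^{-1}\|\psi\|_{L^2([0,s]\times\T_N)} .
\end{equation}
At each time, the covariance matrix of $\psi(s)-e^{s\Delta}\phi(0)$ is at most $\max_iT_i$ times the identity. Under {\bf(H3)}, the energy inequality for the heat equation gives
\begin{equation}\label{Dpsi}
\sup_s\|D_h\psi(s)\|\lesssim\|h\|_\cH ,
\end{equation}
where $D_h$ is the derivative in the direction $h\in\cH$.

\begin{lemma}\label{lem:energy}
Let $u$ solve the equation in \eqref{ueq} with an arbitrary terminal value. Then, for $s\leq t$,
\begin{gather*}
\|\nabla_Nu_N(s)\|^2\leq e^{-c_1(t-s)}\|\nabla_Nu_N(t)\|^2,\qquad\int_s^t\|\Delta_Nu_N(s')\|^2ds'\lesssim\|\nabla_Nu_N(t)\|^2,\\
\|u_N(s)-u_N(t)\|^2\lesssim(t-s)\|\nabla_Nu_N(t)\|^2 .
\end{gather*}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{en}
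\frac{d}{ds}\|\nabla_Nu_N\|^2=2\langle\Delta_Nu_N,\mu'(\phi)^\top\Delta_Nu_N\rangle\geq2(1-\kappa)\|\Delta_Nu_N\|^2\geq c_1\|\nabla_Nu_N\|^2,
\end{equation}
where the last step uses the spectral gap of $-\Delta_N$. This gives the first two bounds. The third follows from the second and $\|\partial_su_N\|\leq2\|\Delta_Nu_N\|$.
\end{proof}

\subsection{Stationary solutions}\label{sec23}

In this subsection the Brownian motions are two-sided and indexed by $\Z^d$. Space-time translations of their increments form a strongly continuous unitary group on $L^2(\Omega)$. We identify a random variable with the stationary field of its translates. By the spectral theorem, $\cG_r$ is a contraction of $L^2(\Omega)$, and $\cG_r\to\cG$ strongly as $r\to\infty$. These operators and their adjoints vanish on constants. The Gaussian field
\[
\psi_r(s)=\sum_i\sqrt{2T_i}\int_{-\infty}^se^{(s-s')(\Delta-r^{-2})}\nabla_i^*dB^i(s')
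\]
has variance at most $\max_iT_i$, and $\psi_r\to\psi_\infty$ in $L^2(\Omega)$.

For $\tilde b\in\cK$, $c\in\R$ and $r\in[1,\infty]$, let $\chi^c_r[\tilde b]$ be the unique solution in $L^2(\Omega)$ of
\begin{equation}\label{chi}
\chi=c+\psi_r+\cG_r\tilde b(\chi).
\end{equation}
It exists because the right side is a $\kappa$-contraction in $\chi$. It has mean $c$ and solves
\begin{equation}\label{chiSDE}
d\chi=\big[\Delta\chi-\Delta\tilde b(\chi)-r^{-2}(\chi-c)\big]ds+\sum_i\sqrt{2T_i}\,\nabla_i^*dB^i .
\end{equation}
This is immediate for $r<\infty$, since the kernel of $\cG_r$ is then integrable. For $r=\infty$ it follows from part (1) of the next lemma. We put
\[
\beta[\tilde b](c)=\bE\,\tilde b(\chi_\infty^c[\tilde b]),\qquad\beta=\beta[b],\qquad\chi^c=\chi_\infty^c[b].
\]
Thus $\Phi(c)=c-\beta(c)$.

\begin{lemma}\label{lem:chi}
{\rm(1)} If $b_k\to\tilde b$ pointwise in $\cK$ and $r_k\to\infty$, then $\chi^c_{r_k}[b_k]\to\chi^c_\infty[\tilde b]$ and $b_k(\chi^c_{r_k}[b_k])\to\tilde b(\chi_\infty^c[\tilde b])$ in $L^2(\Omega)$.

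\smallskip
{\rm(2)} For $\tilde b\in\cK$, the quotient $\xi^{c,c'}=(\chi_\infty^c[\tilde b]-\chi_\infty^{c'}[\tilde b])/(c-c')$ extends to a continuous map from $\R^2$ to $L^2(\Omega)$. The function $\beta[\tilde b]$ is $C^1$, and $|\beta[\tilde b]'|\leq\kappa$.
\end{lemma}

\begin{proof}
(1) Write $\chi=\chi_\infty^c[\tilde b]$. By \eqref{chi},
\[
(1-\kappa)\|\chi^c_{r_k}[b_k]-\chi\|_2\leq\|\psi_{r_k}-\psi_\infty\|_2+\|b_k(\chi)-\tilde b(\chi)\|_2+\|(\cG_{r_k}-\cG)\tilde b(\chi)\|_2 .
\]
Each term tends to zero, the second by dominated convergence. Both claims follow.

(2) By \eqref{mvt}, $\xi^{c,c'}=1+\cG\sM^{c,c'}\xi^{c,c'}$ for a stationary admissible matrix $\sM^{c,c'}$. Hence
\[
\xi^{c,c'}=\sum_{n\geq0}(\cG\sM^{c,c'})^n1,
\]
and this formula also makes sense for $c=c'$. In particular $c\mapsto\chi_\infty^c[\tilde b]$ is Lipschitz into $L^2(\Omega)$. So the entries of $\sM^{c,c'}$, which are bounded, are continuous in probability. Thus $\sM^{c,c'}$ is strongly continuous in $(c,c')$, and $\xi^{c,c'}$ is continuous.

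The difference quotient of $\beta[\tilde b]$ equals $\bE\,\sM^{c,c'}\xi^{c,c'}$, so $\beta[\tilde b]$ is $C^1$. Write $\xi=\xi^{c,c}$, $\sM=\sM^{c,c}$ and $\beta'=\bE\,\sM\xi$. Since $\bE\xi=1$,
\[
\bE\xi^2-1=\|\cG(\sM\xi-\beta')\|_2^2\leq\kappa^2\,\bE\xi^2-(\beta')^2 .
\]
As $\bE\xi^2\geq1$, this gives $|\beta'|\leq\kappa$.
\end{proof}

\subsection{Two deterministic lemmas}

A \emph{cylinder} is a set $Q_r(s,y)=[s-r^2,s+r^2)\times(y+[-r,r)^d)$. In $\R\times\Z^d$ we only use cylinders whose center and radius are integers. In $\R^{1+d}$ we write $Q_R=Q_R(0,0)$. The average of $g$ over $Q$ is $(g)_Q$, and $\|g\|_Q=(g^2)_Q^{1/2}$.

Given cylinders $Q_{r_k}(s_k,y_k)$ with $r_k\to\infty$, the \emph{rescaling} of a function $g$ on $\R\times\Z^d$ is the step function
\[
\widehat g(s,y)=g(s_k+r_k^2s,\ y_k+\lfloor r_ky\rfloor),\qquad(s,y)\in\R^{1+d}.
\]
Lattice operators act on step functions in the obvious way, and we put $\Delta_k=r_k^2\Delta$.

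Let $U\subset\R^{1+d}$ be open. Local conditions on $U$ are always required on each compact subset for large $k$. Let $w_k$ and $g_k$ be step functions with $w_k\wto w$ and $g_k\wto g$ weakly in $L^2_\loc(U)$. We say that $(w_k,g_k)$ is a \emph{forward pair} if
\[
(\partial_s-\Delta_k)w_k+\Delta_kg_k\quad\text{is bounded in }L^2_\loc(U),
\]
and a \emph{backward pair} if this holds with $-\partial_s$ in place of $\partial_s$. A pair of either kind is \emph{contractive} if $g_k-\sM_kw_k\to0$ in $L^2_\loc(U)$ for some admissible matrices $\sM_k=\sM_k(s)$.

\begin{lemma}\label{lem:cc}
Let $\zeta\in C_c^\infty(U)$.

\smallskip
{\rm(1)} For a contractive pair, $|g|\leq\kappa|w|$ a.e.\ and $\limsup_k\|\zeta w_k\|\leq(1-\kappa^2)^{-1/2}\|\zeta w\|$.

\smallskip
{\rm(2)} If $(w_k,g_k)$ is a forward pair and $(v_k,j_k)$ is a backward pair with limit $(v,j)$, then
\[
\int\zeta^2(w_kj_k-g_kv_k)\longrightarrow\int\zeta^2(wj-gv).
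\]
\end{lemma}

\begin{lemma}\label{lem:Liou}
Let $\tilde\beta:\R\to\R$ be $\kappa$-Lipschitz. Suppose that $\varrho\in L^2_\loc(\R^{1+d})$ solves $\partial_s\varrho=\Delta(\varrho-\tilde\beta(\varrho))$ in the sense of distributions, and that $\|\varrho\|_{Q_R}=O(\log R)$ as $R\to\infty$. Then $\varrho$ is constant.
\end{lemma}

\section{Estimates for Malliavin derivatives}\label{sec3}

This section proves Theorem \ref{MR1}. Steps 1--3 give part (1), and Steps 4--6 give part (2). Throughout, $\e\in(0,1)$ is fixed.

\subsection{Step 1: A good event}

Take the Brownian motions in \eqref{GL} to be two-sided, and let $B'$ be an independent family indexed by $\Z^d$. For $y\in\{0,\dots,N-1\}^d$, set
\[
B^{(y)}(\cdot,x)=\begin{cases}B(\cdot,x\bmod N)&\text{if }|x-y|_\infty<N/2,\\ B'(\cdot,x)&\text{otherwise.}\end{cases}
\]
Each $B^{(y)}$ is a family of independent Brownian motions on $\Z^d$, so it defines fields $\chi_r^c=\chi_r^c[b]$. Let $\mathbb G_N=2^{-\lfloor\log_2N\rfloor}\Z\cap[-N^{d+2},N^{d+2}]$. Let $\Omega_N$ be the event that each of the variables
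\begin{equation}\label{four}
(\chi_r^c)_Q,\qquad(b(\chi_r^c))_Q,\qquad\|\chi_r^c-c\|_Q,\qquad\big\|(|\chi_r^c-\chi_r^{c'}|-l)_+\big\|_Q
\end{equation}
is within $r^{-1/4}$ of its expectation. We require this for every $y$, every integer $r\in[N^\e,N]$, all $c,c',l\in\mathbb G_N$ with $l\geq0$, and every cylinder $Q$ of radius $\lceil r^{9/10}\rceil$ centered in $[-N^3,N^3]^{1+d}$. We remove from $\Omega_N$ the null set on which \eqref{GL} or one of the equations \eqref{chiSDE} fails.

\begin{lemma}\label{lem:good}
We have $\bP(\Omega_N^c)\lesssim\exp(-c_1N^{\e/5})$.
\end{lemma}

\begin{proof}
Shift $\dot B^{(y)}$ by $h\in L^2(\R\times\Z^d)^d$. Since $\sqrt\lambda/(r^{-2}+\lambda)\leq r$, this changes $\psi_r$ by at most $Cr\|h\|$ in $L^2(\R\times\Z^d)$. By \eqref{G1} and induction, it changes every Picard iterate of \eqref{chi} by at most $Cr\|h\|/(1-\kappa)$ in the same norm. The variables \eqref{four}, computed from a Picard iterate, therefore satisfy \eqref{conc} with
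\[
L\leq Cr|Q|^{-1/2}\leq Cr^{1-\frac{9}{20}(d+2)}\leq Cr^{-7/20},
\]
uniformly in all parameters. The inequality passes to the limit of the iterates. So each condition fails with probability at most $2\exp(-c_1r^{1/5})$, and the number of conditions is polynomial in $N$.
\end{proof}

\subsection{Step 2: Homogenization on all scales}

Consider a sequence $N_k\to\infty$ and, for each $k$, one realization in $\Omega_{N_k}$. Take cylinders $Q_{r_k}(s_k,y_k)$ and integers $c_k$ such that
\begin{equation}\label{range}
N_k^\e\leq r_k\leq N_k,\quad|s_k|\leq N_k^3/2,\quad y_k\in\{0,\dots,N_k-1\}^d,\quad|c_k|\leq N_k^{d+2}/2 .
\end{equation}
The number $c_k$ will be a local density, which we do not assume to be bounded. Put
\[
b_k=b(c_k+\cdot)-b(c_k)\in\cK,
\]
where real numbers are identified with constant configurations. The second derivatives of $b_k$ are uniformly bounded. Passing to a subsequence, we may assume that $b_k$ and $b_k'$ converge locally uniformly, with $b_k\to b_\infty\in\cK$. Write $\beta_\infty=\beta[b_\infty]$.

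Let $U\subset\R^{1+d}$ be open. Assume that each compact subset of $U$ corresponds under the rescaling, for large $k$, to points $(s,x)$ with $s>0$ and $|x-y_k|_\infty<N_k/2-1$.

\begin{proposition}\label{prop:hom}
Suppose that $\phi_k:=\widehat\phi-c_k\wto\varrho$ in $L^2_\loc(U)$.

\smallskip
{\rm(1)} We have $b_k(\phi_k)\wto\beta_\infty(\varrho)$ in $L^2_\loc(U)$.

\smallskip
{\rm(2)} If $(v_k,j_k)$ is a backward pair on $U$ with limit $(v,j)$, and $j_k-b_k'(\phi_k)^\top v_k\to0$ in $L^2_\loc(U)$, then $j=\beta_\infty'(\varrho)v$.
\end{proposition}

\begin{proof}
For a dyadic rational $c$, let $\chi_k^c$ be the rescaling of $\chi_{r_k}^{c_k+c}[b]-c_k=\chi^c_{r_k}[b_k]$, built from $B^{(y_k)}$. Note that $c_k+c\in\mathbb G_{N_k}$ for large $k$, and that the cylinders in \eqref{four} shrink to points after rescaling. The definition of $\Omega_N$ and Lemma \ref{lem:chi}(1) show that $\chi_k^c$ is bounded in $L^2_\loc$ and that
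\[
\chi_k^c\wto c,\qquad b_k(\chi_k^c)\wto\beta_\infty(c).
\]

(1) The sequence $b_k(\phi_k)$ is bounded in $L^2_\loc(U)$. Consider a subsequence along which it has a weak limit $g$. On $U$ the noises in \eqref{GL} and \eqref{chiSDE} coincide, so
\[
(\partial_s-\Delta_k)(\phi_k-\chi_k^c)+\Delta_k\big(b_k(\phi_k)-b_k(\chi_k^c)\big)=\chi_k^c-c .
\]
By \eqref{mvt}, we have a contractive forward pair. Lemma \ref{lem:cc}(1) gives $|g-\beta_\infty(c)|\leq\kappa|\varrho-c|$ a.e., for all dyadic $c$. Letting $c\to\varrho(s,y)$ at each point, we get $g=\beta_\infty(\varrho)$. This proves (1). The same lemma gives, for $\zeta\in C_c^\infty(U)$,
\begin{equation}\label{loceq}
\limsup_k\|\zeta(\phi_k-\chi_k^c)\|\leq C\|\zeta(\varrho-c)\| .
\end{equation}

(2) Fix dyadic rationals $c\neq c'$ and put
\[
\xi_k=\frac{\chi_k^c-\chi_k^{c'}}{c-c'},\qquad g_k=\frac{b_k(\chi_k^c)-b_k(\chi_k^{c'})}{c-c'},\qquad\beta^{c,c'}=\frac{\beta_\infty(c)-\beta_\infty(c')}{c-c'} .
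\]
By \eqref{chiSDE}, $(\xi_k,g_k)$ is a forward pair with limit $(1,\beta^{c,c'})$. Lemma \ref{lem:cc}(2) and \eqref{comm} yield
\begin{equation}\label{tartar}
\int\zeta^2(j-\beta^{c,c'}v)=\lim_k\int\zeta^2v_k\,\big(b_k'(\phi_k)\xi_k-g_k\big).
\end{equation}
Write $g_k=\sM_k\xi_k$ as in \eqref{mvt}. The entries in row $x$ of $b_k'(\phi_k)-\sM_k$ are bounded by $2$. They are also bounded by $C(|\phi_k-\chi_k^c|_*+|\phi_k-\chi_k^{c'}|_*)(x)$. Hence, for every integer $K\geq1$,
\[
|b_k'(\phi_k)\xi_k-g_k|\leq CK\big(|\phi_k-\chi_k^c|_*+|\phi_k-\chi_k^{c'}|_*\big)+2\,\big|(|\xi_k|-K)_+\big|_* .
\]
Put $\delta_K(c,c')=\|(|\xi^{c,c'}|-K)_+\|_2$, with $\xi^{c,c'}$ as in Lemma \ref{lem:chi}(2) for $\tilde b=b_\infty$. Use the last variable in \eqref{four} with $l=K|c-c'|$. By Jensen's inequality and Lemma \ref{lem:chi}(1),
\[
\limsup_k\|\zeta(|\xi_k|-K)_+\|\leq\delta_K(c,c')\|\zeta\| .
\]
Also $\limsup_k\|\zeta v_k\|\leq C\|\zeta v\|$, because $(v_k,j_k)$ is contractive. Together with \eqref{loceq}, these bounds show that the absolute value of \eqref{tartar} is at most
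\[
C\|\zeta v\|\,\Big\|\zeta\big(K|\varrho-c|+K|\varrho-c'|+\delta_K(c,c')\big)\Big\| .
\]
Here $C$ does not depend on $\zeta,c,c'$ or $K$. Let $\zeta^2$ run through an approximate identity. Lebesgue's differentiation theorem gives, almost everywhere,
\[
|j-\beta^{c,c'}v|\leq C|v|\big(K|\varrho-c|+K|\varrho-c'|+\delta_K(c,c')\big),
\]
simultaneously for the countably many triples $(c,c',K)$. At a fixed point, let $c,c'\to\varrho(s,y)$ and use Lemma \ref{lem:chi}(2). We get $|j-\beta_\infty'(\varrho)v|\leq C|v|\,\delta_K(\varrho,\varrho)$, and the right side tends to zero as $K\to\infty$.
\end{proof}

\subsection{Step 3: Proof of \eqref{D1}}\label{sec33}

The almost sure bound in Theorem \ref{MR1}(1) follows from \eqref{Du} and Lemma \ref{lem:energy}. For \eqref{D1} we will only use the following consequence of {\bf(H2)}:
\begin{equation}\label{H2weak}
\sup_N\bE\|\phi_N(0)\|^2<\infty,\qquad\int g\,\phi_N(0)\to\int g\,\rho_0\ \text{ in probability for all }g\in C^\infty(\T^d).
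\end{equation}

We first look at the limiting equations. Let $\bar\cG$ be the analogue of $\cG$ on $L^2([0,t]\times\T^d)$, and put $\bar\psi(s)=e^{s\Delta}\rho_0$. The rescaled operators $\cG$ and their adjoints converge strongly to $\bar\cG$ and $\bar\cG^*$, since their symbols converge boundedly. Testing against Fourier modes shows that \eqref{hydro} is equivalent to
\begin{equation}\label{hydro2}
\rho=\bar\psi+\bar\cG\beta(\rho).
\end{equation}
In the same way, \eqref{back} is equivalent to
\[
\bar v=e^{(t-\cdot)\Delta}\Delta f+\bar\cG^*(\beta'(\rho)\bar v),\qquad\bar u(s)=f+\int_s^t\Phi'(\rho)\bar v\,ds',
\]
with $\bar v=\Delta\bar u$. Since $|\beta'|\leq\kappa$, both problems have unique solutions by contraction.

By \eqref{H2weak} and the covariance bound stated after \eqref{mild}, $\psi_N$ is bounded in $L^2(\Omega\times[0,t]\times\T^d)$. Its integral against any smooth function converges in probability to that of $\bar\psi$. Let $\mathcal E_N$ be the random variable inside the expectation in \eqref{D1}. It is uniformly bounded, so we only need $\mathcal E_N\to0$ in probability.

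Suppose that $\bP(\mathcal E_N>\delta)\geq\delta$ along a subsequence, for some $\delta>0$. By Markov's inequality, the preceding paragraph and Lemma \ref{lem:good}, we can choose realizations in $\Omega_N$ along which
\[
\mathcal E_N>\delta\qquad\text{and}\qquad\psi_N\wto\bar\psi\ \text{ in }L^2([0,t]\times\T^d).
\]
By \eqref{mild} and Lemma \ref{lem:energy}, along a further subsequence,
\[
\phi_N\wto\varrho,\qquad v_N:=\Delta_Nu_N\wto v,\qquad j_N:=b'(\phi_N)^\top v_N\wto j .
\]
Applying $\Delta$ to \eqref{ueq} shows that $(v_N,j_N)$ is a backward pair. We use Proposition \ref{prop:hom} with $r_k=N_k$, $(s_k,y_k)=(0,0)$, $c_k=0$ and $U=(0,t)\times(-\frac12,\frac12)^d$. Part (1) lets us pass to the limit in \eqref{mild}. Hence $\varrho$ solves \eqref{hydro2}, that is, $\varrho=\rho$. Part (2) then gives $j=\beta'(\rho)v$. Therefore, for every $s\in[0,t]$,
\[
u_N(s)=u_N(t)+\int_s^t(v_N-j_N)\,ds'\ \wto\ \bar u(s):=f+\int_s^t\Phi'(\rho)v\,ds' .
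\]
It follows that $\Delta\bar u=v$, so $\bar u(s)=P_{s,t}f$.

Since $\|\nabla_Nu_N(s)\|\lesssim1$, the discrete Rellich theorem shows that $u_N(s)\to\bar u(s)$ strongly in $L^2(\T^d)$ for each $s$. By dominated convergence this also holds in $L^2([0,t]\times\T^d)$. Finally, $\nabla_Nu_N\wto\nabla\bar u$ and
\[
\int_0^t\|\nabla_Nu_N\|^2ds=-\int_0^t\langle u_N,v_N\rangle\,ds\longrightarrow-\int_0^t\langle\bar u,\Delta\bar u\rangle\,ds=\int_0^t\|\nabla\bar u\|^2ds .
\]
So $\nabla_Nu_N\to\nabla\bar u$ strongly. By \eqref{Du}, $\mathcal E_N\to0$, which is a contradiction. This proves \eqref{D1}.

\begin{remark}\label{rem:Phi}
The same argument proves the hydrodynamic limit: tested against smooth functions of space and time, $\phi_N\to\rho$ and $\mu(\phi_N)\to\Phi(\rho)$ in probability. Apply this to the classical model started from the invariant product of copies of $\nu_\gamma$. The profile is the constant $\int r\,\nu_\gamma(dr)$, while $\int V'd\nu_\gamma=\gamma$. Hence $\Phi(\int r\,\nu_\gamma(dr))=\gamma$.
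\end{remark}

\subsection{Step 4: Mean oscillation of the solution}

We assume {\bf(H3)} for the rest of this section. Put $\tau_1=(t+1)N^2$, $\psi^\dagger=\psi\mathbf 1_{[0,\tau_1]}$ and $\ell=\lceil N^{\e/2}\rceil$. Choose $C_1$ such that $\|\psi(s,x)\|_2\leq C_1-1$ for all $N,s,x$. Let $\Omega_N'$ be the event that
\begin{equation}\label{good2}
\|\psi^\dagger\|_Q\leq C_1\quad\text{and}\quad|(\psi^\dagger-\bE\psi^\dagger)_Q|\leq\ell^{-1/4}\qquad\text{for every cylinder $Q$ of radius $\ell$.}
\end{equation}
By \eqref{Dpsi}, these variables satisfy \eqref{conc} with $L\lesssim\ell^{-d/2}$. By periodicity, only polynomially many conditions are involved. Hence
\begin{equation}\label{Pgood2}
\bP\big((\Omega'_N)^c\big)\lesssim\exp(-c_1N^{\e/4}).
\end{equation}
On $\Omega_N'$, a covering argument gives $\|\psi^\dagger\|_Q\lesssim1$ for all cylinders of radius at least $\ell$, and $\|\psi^\dagger\|_{L^2(\R\times\T_N)}\lesssim N^{(d+2)/2}$.

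Let $\theta\in L^2(\R\times\T_N)$ be the unique solution of $\theta=\cG b(\theta+\psi^\dagger)$. By causality and \eqref{mild}, $\theta=0$ at negative times and $\theta=\phi-\psi$ on $[0,\tau_1]$. On the whole of $\R\times\Z^d$,
\begin{equation}\label{theta}
(\partial_s-\Delta)\theta=-\Delta b(\theta+\psi^\dagger).
\end{equation}
On $\Omega_N'$ we have $\|\theta\|_{L^2(\R\times\T_N)}\lesssim N^{(d+2)/2}$. Therefore, for a cylinder $Q$ of radius $r$,
\begin{equation}\label{crude}
\|\theta\|_Q\lesssim(N/r)^{(d+2)/2}+N/r .
\end{equation}

\begin{lemma}\label{lem:BMO}
Let $\Theta=\sup_Q\|\theta-(\theta)_Q\|_Q$, where $Q$ runs over all cylinders of radius at least $N^\e$. Then $\Theta\lesssim1$ on $\Omega_N'$.
\end{lemma}

Before the proof, note that comparing averages on concentric cylinders of doubling radii gives
\begin{equation}\label{tele}
\big\|\theta-(\theta)_{Q_r(s,y)}\big\|_{Q_{Rr}(s,y)}\leq C\,\Theta\log(2R)\qquad(r\geq N^\e,\ R=1,2,\dots).
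\end{equation}

\begin{proof}
By \eqref{crude}, $\Theta\lesssim N^{(d+2)/2}$. If the lemma fails, there are $N_k\to\infty$ and realizations in $\Omega'_{N_k}$ with $\Theta_k\to\infty$. Choose a cylinder of radius $r_k\geq N_k^\e$ on which the mean oscillation is at least $\Theta_k/2$, and let $a_k$ be the average of $\theta$ on it. Rescale around this cylinder and put
\[
\theta_k=\frac{\widehat\theta-a_k}{\Theta_k},\qquad\tilde b_k=\frac{b(a_k+\Theta_k\,\cdot)-b(a_k)}{\Theta_k}\in\cK,\qquad g_k=\tilde b_k\Big(\theta_k+\frac{\widehat{\psi^\dagger}}{\Theta_k}\Big).
\]
Then $(\theta_k)_{Q_1}=0$ and $\|\theta_k\|_{Q_1}\geq1/2$, while $\|\theta_k\|_{Q_R}\leq C\log(2R)$ by \eqref{tele}. The restriction of $\tilde b_k$ to constant configurations is a $\kappa$-Lipschitz function on $\R$ that vanishes at $0$. Along a subsequence, these restrictions converge to a $\kappa$-Lipschitz function $\tilde\beta$, and $(\theta_k,g_k)\wto(\theta_\infty,g)$ in $L^2_\loc(\R^{1+d})$.

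Since $\widehat{\psi^\dagger}/\Theta_k\to0$ in $L^2_\loc$, \eqref{theta} and \eqref{mvt} show that $(\theta_k-c,\,g_k-\tilde b_k(c))$ is a contractive forward pair for each constant $c$. Lemma \ref{lem:cc}(1) gives $|g-\tilde\beta(c)|\leq\kappa|\theta_\infty-c|$ for all rational $c$, so $g=\tilde\beta(\theta_\infty)$. Passing to the limit in \eqref{theta}, we see that $\theta_\infty$ satisfies the assumptions of Lemma \ref{lem:Liou}. It is therefore constant, and it vanishes because its mean on $Q_1$ is zero.

Lemma \ref{lem:cc}(1) with $c=0$ now shows that $\theta_k\to0$ strongly in $L^2_\loc$. This contradicts $\|\theta_k\|_{Q_1}\geq1/2$.
\end{proof}

\subsection{Step 5: A uniform bound on $\Delta u$}

\begin{proposition}\label{prop:sup}
On $\Omega_N\cap\Omega_N'$ we have $\sup_{[0,\tau]\times\T_N}N^2|\Delta u|\lesssim N^{\e(d+4)/2}$.
\end{proposition}

\begin{proof}
Let $\sM(s)=b'(\phi(s))$ for $s\in[0,\tau_1]$, and $\sM(s)=0$ otherwise. Put
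\[
v^0(s)=\mathbf 1_{\{s\leq\tau\}}\,e^{(\tau-s)\Delta}N^2\Delta\Pi_Nf .
\]
Then $|v^0|\lesssim1$ and $\|v^0\|^2_{L^2(\R\times\T_N)}=\frac12N^4\|\nabla\Pi_Nf\|^2\lesssim N^{d+2}$. Let $v\in L^2(\R\times\T_N)$ be the unique solution of $v=\cG^*\sM^\top(v+v^0)$. It vanishes for $s>\tau$, and $v+v^0=N^2\Delta u$ on $[0,\tau]$ by \eqref{ueq}. It satisfies \eqref{crude} in place of $\theta$, and
\begin{equation}\label{veq}
(-\partial_s-\Delta)v=-\Delta\sM^\top(v+v^0)\qquad\text{on }\R\times\Z^d .
\end{equation}
We claim that, on $\Omega_N\cap\Omega_N'$,
\begin{equation}\label{morrey}
\cV:=\sup_{r\geq N^\e}\ \sup_{(s,y)}\ (r/N)^\e\,\|v\|_{Q_r(s,y)}\lesssim1 .
\end{equation}

This claim implies the proposition. Indeed, with $r=\lceil N^\e\rceil$ it bounds the unnormalized $L^2$ norm of $v$ on each $Q_r(s,y)$ by $CN^\e N^{\e(d+2)/2}$. By \eqref{veq}, $|\partial_sv(s,x)|$ is bounded by a constant times $1+\sum_{x'}|v(s,x')|$, where $x'$ runs over a fixed neighborhood of $x$. The embedding $H^1(0,1)\subset L^\infty(0,1)$ then gives $|v|\lesssim N^{\e(d+4)/2}$.

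\smallskip
\emph{Blow-up of $v$.} Suppose that \eqref{morrey} fails. By \eqref{crude}, there are $N_k\to\infty$ and realizations in $\Omega_{N_k}\cap\Omega_{N_k}'$ with $\cV_k\to\infty$. Choose $Q_{r_k}(s_k,y_k)$ achieving at least half of the supremum, with $y_k\in\{0,\dots,N_k-1\}^d$. Again by \eqref{crude}, $r_k/N_k\to0$. In particular $n_k:=\|v\|_{Q_{r_k}(s_k,y_k)}\to\infty$. Put
\[
v_k=\widehat v/n_k,\qquad j_k=\sM^\top\big(v_k+\widehat{v^0}/n_k\big).
\]
Then
\[
\|v_k\|_{Q_1}=1,\qquad\|v_k\|_{Q_R}\leq2R^{-\e}\quad(R=1,2,\dots).
\]
Along a subsequence, $(v_k,j_k)$ is a contractive backward pair on $\R^{1+d}$, with limit $(v_\infty,j)$. Lemma \ref{lem:cc}(1) and \eqref{veq} give
\begin{equation}\label{vinf}
v_\infty\neq0,\qquad\|v_\infty\|_{Q_R}\leq2R^{-\e},\qquad(-\partial_s-\Delta)v_\infty=-\Delta j .
\end{equation}
We may assume that the rescaled initial time $-s_k/r_k^2$ converges to some $s_*\in[-\infty,\infty]$. Clearly $j=0$ on $\{s<s_*\}$.

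\smallskip
\emph{Blow-up of $\phi$.} Suppose that $s_*<\infty$ and let $U=\{s>s_*\}$. We show that $j$ is a constant multiple of $v_\infty$ on $U$.

We have $s_k\geq-Cr_k^2$. Also $s_k\leq\tau+r_k^2$, because $v$ vanishes after time $\tau$. Since $r_k/N_k\to0$, compact subsets of $U$ correspond to times in $(0,\tau_1)$ and to sites at distance $o(N_k)$ from $y_k$. Let $c_k$ be the integer part of the average of $\theta$ on $Q_{r_k}(s_k,y_k)$. By \eqref{crude}, \eqref{range} holds for large $k$. We are thus in the setting of Step 2, and we use its notation $b_k$, $b_\infty$, $\beta_\infty$.

Put $\theta_k=\widehat\theta-c_k$ and $g_k=b_k(\theta_k+\widehat{\psi^\dagger})$. By Lemma \ref{lem:BMO} and \eqref{tele}, along a subsequence $(\theta_k,g_k)\wto(\theta_\infty,g)$ in $L^2_\loc(\R^{1+d})$, where
\[
\|\theta_\infty\|_{Q_R}=O(\log R),\qquad(\partial_s-\Delta)\theta_\infty=-\Delta g .
\]
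For $s\geq0$ we have $\bE\psi(s)=e^{s\Delta}\rho_0(\cdot/N)$, and $\rho_0$ is continuous under {\bf(H3)}. So $\bE\psi$ is bounded, and its oscillation at nonnegative times within a cylinder of radius $o(N)$ tends to zero. Together with \eqref{good2}, this shows that along a subsequence $\widehat{\psi^\dagger}\wto\bar c$ on $U$, for some constant $\bar c$. Thus
\[
\widehat\phi-c_k\wto\varrho:=\theta_\infty+\bar c\quad\text{on }U,
\]
and Proposition \ref{prop:hom}(1) gives $g=\beta_\infty(\varrho)$ there.

On $\{s<s_*\}$, both $\theta_\infty$ and $g$ are constant, because $\theta$ and $\psi^\dagger$ vanish at negative times. Hence $g-\beta_\infty(\varrho)$ depends only on $s$, and
\[
\partial_s\varrho=\Delta(\varrho-\beta_\infty(\varrho))\quad\text{on all of }\R^{1+d}.
\]
By Lemma \ref{lem:Liou}, $\varrho$ is constant. By Proposition \ref{prop:hom}(2), $j=\beta_\infty'(\varrho)v_\infty$ on $U$.

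\smallskip
\emph{Conclusion.} In all cases, \eqref{vinf} becomes $-\partial_sv_\infty=a(s)\Delta v_\infty$, where $a$ is constant on each side of $s_*$ and takes values in $[1-\kappa,1+\kappa]$. After a bi-Lipschitz change of time this is the heat equation. Its interior estimate gives
\[
\sup_{Q_R}|v_\infty|\leq C\|v_\infty\|_{Q_{CR}}\leq CR^{-\e}.
\]
Letting $R\to\infty$ yields $v_\infty=0$, which contradicts \eqref{vinf}. This proves \eqref{morrey}.
\end{proof}

\subsection{Step 6: Proof of \eqref{D2}}

The bound $\|DF_N\|_\cH\lesssim1$ follows from part (1) of the theorem and $|\partial_\eta q|\leq C$. Let $h=(h^0,h^1,\dots,h^d)\in\cH$ have norm one, and put $w=D_h\phi$. Differentiating \eqref{mild} gives $w=D_h\psi+\cG b'(\phi)w$. By \eqref{G1} and \eqref{Dpsi},
\[
\int_0^\tau\|w(s)\|^2ds\lesssim N^2 .
\]
The second variation $\tilde w=D_hD_h\phi$ solves
\[
\partial_s\tilde w=\Delta\mu'(\phi)\tilde w+\Delta\,\mu''(\phi)[w,w],\qquad\tilde w(0,x)=\partial^2_\eta q(x/N,\eta_x)\,h^0(x)^2,
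\]
where $|\mu''(\phi)[w,w]|\lesssim|w|_*^2$. By \eqref{dual},
\[
D^2F_N[h,h]=N^{-d/2}\Big(\langle u(0),\tilde w(0)\rangle+\int_0^\tau\big\langle\Delta u,\mu''(\phi)[w,w]\big\rangle\,ds\Big).
\]
Put $X_N=\sup_{[0,\tau]\times\T_N}N^2|\Delta u|$. Equation \eqref{ueq} gives $|u(0)|\lesssim1+X_N$. Since $D^2F_N$ is symmetric, we conclude that
\[
\|D^2F_N\|_{\rm op}\lesssim N^{-d/2}\big(1+\max_x|\eta_x|\big)(1+X_N).
\]
Lemma \ref{lem:energy} gives the deterministic bound $X_N\lesssim N^{1+d/2}$. Combining it with Proposition \ref{prop:sup}, Lemma \ref{lem:good} and \eqref{Pgood2}, we get $\|X_N\|_{2p}\lesssim N^{\e(d+4)/2}$. Also $\|\max_x|\eta_x|\|_{2p}\lesssim N^\e$. Since $\e$ is arbitrary, \eqref{D2} follows, and Theorem \ref{MR1} is proved. \qed

\section{Gaussian fluctuation: Proof of Theorem \ref{MR2}}\label{sec4}

\subsection{Limiting covariance}

Consider the Wiener integral
\[
I_t^N(f)=N^{-d/2-1}\sum_{i=1}^d\sum_{x\in\T_N}\sqrt{2T_i}\int_0^{N^2t}\Pi_N\big(\partial_iP_{s/N^2,t}f\big)(x)\,dB^i(s,x).
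\]
Cell averaging converges strongly to the identity in $L^2$. Hence \eqref{D1} says that $\bE\,\Gamma(G_N)\to0$ for the centered variable $G_N=Y_t^N(f)-Y_0^N(P_{0,t}f)-I_t^N(f)$. By \eqref{PI},
\begin{equation}\label{lin}
\big\|Y_t^N(f)-Y_0^N(P_{0,t}f)-I_t^N(f)\big\|_2\longrightarrow0 .
\end{equation}
The family $I^N$ is Gaussian and independent of $Y_0^N$, and
\begin{equation}\label{covI}
\bE\big[I_t^N(f)I_{t'}^N(g)\big]\longrightarrow2\sum_iT_i\int_0^{t\wedge t'}\langle\partial_iP_{s,t}f,\partial_iP_{s,t'}g\rangle\,ds .
\end{equation}

Under {\bf(H3)}, the function $\sigma_0$ is continuous, so $\Var\,Y_0^N(g)\to\|\sigma_0g\|^2$ for all $g\in L^2(\T^d)$. With \eqref{lin} and \eqref{covI}, this gives the limit in \eqref{var}. If the limit were zero, $P_{s,t}f$ would be constant in space for almost every $s$. Since $s\mapsto P_{s,t}f$ is continuous in $L^2$, $f$ would be constant.

\subsection{Quantitative central limit theorem and f.d.d. convergence}

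Because $\|Y_0^N(g)\|_2\lesssim\|g\|$, the convergence of the finite-dimensional distributions of $Y_0^N$ extends to test functions in $L^2(\T^d)$. Then \eqref{lin} and \eqref{covI} show that the finite-dimensional distributions of $Y^N$ converge to those of \eqref{OU}.

Under {\bf(H3)}, the initial spins are independent and have bounded fourth moments. Lyapunov's theorem identifies $Y_0$ as a Gaussian white noise with intensity $\sigma_0^2$.

Let $f$ be non-constant and $N$ large. Then $\nabla u(\tau)=\nabla\Pi_Nf\neq0$, and $u$ is continuous in time. So $\|DF_N\|_\cH>0$ almost surely, and $F_N$ has a density by the Bouleau--Hirsch criterion \cite[Theorem 2.1.3]{Nualart}. Proposition \ref{2ndP}, Theorem \ref{MR1}(2) and \eqref{var} now give \eqref{TV}.

\subsection{Tightness}

Fix $t_0>0$. We show that, for $0\leq t'<t\leq t_0$,
\begin{equation}\label{tight}
\big\|Y_t^N(f)-Y_{t'}^N(f)\big\|_4\lesssim\|f\|_{C^2}(t-t')^{1/2},
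\end{equation}
with a constant independent of $f$, $t$ and $t'$.

Let $u$ and $u'$ solve \eqref{ueq} with terminal times $N^2t$ and $N^2t'$, and write $f_N=u_N(t)$. On $[t',t]$, the function $w=u_N-f_N$ satisfies $\partial_sw=-\mu'(\phi)^\top(\Delta_Nw+\Delta_Nf_N)$. As in \eqref{en},
\[
\frac{d}{ds}\|\nabla_Nw\|^2\geq2(1-\kappa)\|\Delta_Nw\|^2-4\|\Delta_Nw\|\,\|\Delta_Nf_N\|\geq-C\|f\|_{C^2}^2 .
\]
Together with the last bound of Lemma \ref{lem:energy}, this gives
\[
\|w(t')\|^2+\|\nabla_Nw(t')\|^2\lesssim\|f\|_{C^2}^2(t-t').
\]
On $[0,t']$, the difference $u_N-u_N'$ solves the backward equation with terminal value $w(t')$. We apply Lemma \ref{lem:energy} to it, and also to $u_N$ on $[t',t]$. By \eqref{Du},
\[
\Gamma\big(Y_t^N(f)-Y_{t'}^N(f)\big)\lesssim\|f\|_{C^2}^2(t-t').
\]
The observation after \eqref{PI} now gives \eqref{tight}.

Choose $\alpha'\in(2+d/2,\alpha)$. Summing over a trigonometric basis and using Minkowski's inequality, we get
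\[
\bE\|Y^N_t-Y^N_{t'}\|_{H^{-\alpha'}}^4\lesssim(t-t')^2,\qquad\bE\|Y_0^N\|_{H^{-\alpha'}}^4\lesssim1 .
\]
Kolmogorov's criterion and the compact embedding $H^{-\alpha'}\subset H^{-\alpha}$ give tightness in $C([0,t_0];H^{-\alpha})$. This completes the proof of Theorem \ref{MR2}. \qed

\section{Proof of Theorem \ref{MR3}}\label{sec5}

For $g$ with zero sum on $\T_N$, put $\|g\|_{-1}^2=\langle g,(-\Delta)^{-1}g\rangle$. Two solutions with the same noise and the same total mass satisfy
\begin{equation}\label{contr}
\frac{d}{ds}\|\phi-\phi'\|_{-1}^2\leq-2(1-\kappa)\|\phi-\phi'\|^2\leq-c_1N^{-2}\|\phi-\phi'\|_{-1}^2 .
\end{equation}
For a square-integrable solution with total mass $cN^d$, It\^o's formula gives
\begin{equation}\label{ito}
\frac{d}{ds}\bE\|\phi-c\|_{-1}^2\leq-2(1-\kappa)\,\bE\|\phi-c\|^2+2N^d\max_iT_i .
\end{equation}
Let $\phi^S$ be the solution started from the constant $c$ at time $-S$. By \eqref{contr} and \eqref{ito}, it converges in $L^2(\Omega)$ at each time, as $S\to\infty$, to a stationary solution $\phi$. Its marginal $\pi_N$ is translation invariant, and \eqref{contr} shows that it is the only invariant measure with this mass. From \eqref{ito} we get $\bE\|\phi_N(0)\|^2\lesssim1$.

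Let $\mathcal A_0$ be the $\sigma$-field generated by the noise before time $0$. For $t\geq0$, let $F_N=Y_t^N(f)$, and let $F_N^S$ be the same variable computed from $\phi^S$. The Gaussian Poincar\'e inequality, \eqref{Du} and the exponential decay in Lemma \ref{lem:energy} give
\[
\Var\,\bE[F^S_N\,|\,\mathcal A_0]\leq\sum_{i,x}\bE\int_{-S}^0|D^i_{s,x}F_N^S|^2ds\lesssim e^{-c_1t},
\]
uniformly in $S$ and $t$. Letting $S\to\infty$,
\begin{equation}\label{past}
\Var\,\bE[F_N\,|\,\mathcal A_0]\lesssim e^{-c_1t}.
\end{equation}
For $t=0$ this says that $\Var\,Y_0^N(f)\lesssim1$. Hence $\pi_N$ satisfies \eqref{H2weak} with $\rho_0\equiv c$. By Section \ref{sec33}, \eqref{D1} holds with $P_{s,t}=e^{(t-s)\Phi'(c)\Delta}$.

The Gaussian Poincar\'e inequality, applied conditionally on $\mathcal A_0$, now shows that
\[
\big\|F_N-\bE[F_N\,|\,\mathcal A_0]-I_t^N(f)\big\|_2\longrightarrow0 .
\]
By \eqref{past}, $\limsup_N\|F_N-I_t^N(f)\|_2^2\lesssim e^{-c_1t}$. The variable $I_t^N(f)$ is Gaussian, and by \eqref{covI} its variance tends to
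\[
\sum_{k\neq0}\frac{\sum_iT_ik_i^2}{\Phi'(c)|k|^2}\Big(1-e^{-8\pi^2\Phi'(c)|k|^2t}\Big)|\cF f(k)|^2 .
\]
The law of $F_N$ does not depend on $t$. Letting $t\to\infty$ proves the convergence in law, and the convergence of the variances to \eqref{SF}.

For the last assertion, let $C_N(x)={\rm Cov}_{\pi_N}(\phi(0),\phi(x))$. Take $f(y)=\sqrt2\cos(2\pi y_i)$ in \eqref{SF}. By translation invariance,
\[
\sum_{x\in\T_N}C_N(x)\cos(2\pi x_i/N)\longrightarrow T_i/\Phi'(c).
\]
For $N\geq2$, this sum does not change if $C_N$ is replaced by $C_N-a_N$. If $|C_N-a_N|\leq g$ with $g\in\ell^1(\Z^d)$, dominated convergence gives
\[
\frac{|T_i-T_j|}{\Phi'(c)}\leq\lim_{N\to\infty}\sum_{x\in\Z^d}g(x)\,\big|\cos(2\pi x_i/N)-\cos(2\pi x_j/N)\big|=0
\]
for all $i$ and $j$. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:cc}}

View $\Delta_k$ as a finite difference operator on $L^2(\R^{1+d})$, and let $\lambda_k$ be the symbol of $-\Delta_k$. Put $\cG^{(k)}=(1+\partial_s-\Delta_k)^{-1}(-\Delta_k)$, and define $\cG^{(\infty)}$ in the same way with the Laplacian of $\R^d$. These operators are contractions. Their symbols converge pointwise, so $\cG^{(k)}\to\cG^{(\infty)}$ strongly, and likewise for the adjoints. We first prove that every forward pair satisfies
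\begin{equation}\label{key}
\zeta(w_k-w)-\cG^{(k)}\big[\zeta(g_k-g)\big]\longrightarrow0\quad\text{in }L^2(\R^{1+d}).
\end{equation}

Let $\zeta_k(s,y)=\zeta(s,\lfloor r_ky\rfloor/r_k)$ and $E_k=(\partial_s-\Delta_k)w_k+\Delta_kg_k$. The step function $\varsigma_k=\zeta_kw_k-\cG^{(k)}(\zeta_kg_k)$ solves
\begin{equation}\label{sigma}
(1+\partial_s-\Delta_k)\varsigma_k=(\zeta_k+\partial_s\zeta_k)w_k+\zeta_kE_k-[\Delta_k,\zeta_k](w_k-g_k).
\end{equation}
On the lattice, the commutator is given by
\[
[\Delta,\zeta]J=-J\Delta\zeta-\sum_i\nabla_i^*\big((J+J(\cdot+e_i))\nabla_i\zeta\big).
\]
So the right side of \eqref{sigma} equals $H_k^0+\sum_ir_k\nabla_i^*H_k^i$, where the $H^i_k$ are bounded in $L^2$ and have a common compact support. This has two consequences for the Fourier transforms $\cF\varsigma_k(\omega,p)$. They are locally bounded and equicontinuous, uniformly in $k$, and
\[
\int\big(1+|\omega|+\lambda_k(p)\big)\,|\cF\varsigma_k|^2\,d\omega\,dp\leq C .
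\]
Since $\varsigma_k$ is a step function, the bound on its discrete gradient gives
\[
\|\varsigma_k(\cdot,\cdot+z)-\varsigma_k\|\leq C(|z|+r_k^{-1}),\qquad z\in\R^d .
\]
Averaging the square of this bound over $|z|\leq1/K$ controls the frequencies $|p|\geq K$. Altogether, the $L^2$ norm of $\cF\varsigma_k$ outside $\{|\omega|\leq K,\ |p|\leq K\}$ is $O(K^{-1/2}+r_k^{-1})$. By the Arzel\`a--Ascoli theorem, $(\varsigma_k)$ is precompact in $L^2$.

The weak limit of $\varsigma_k$ is $\zeta w-\cG^{(\infty)}(\zeta g)$, so the convergence is strong. Since $\zeta_k\to\zeta$ uniformly and $\cG^{(k)}(\zeta g)\to\cG^{(\infty)}(\zeta g)$, this proves \eqref{key}. By time reversal, backward pairs satisfy \eqref{key} with the adjoint of $\cG^{(k)}$.

\smallskip
(1) By \eqref{key}, $\|\zeta(w_k-w)\|^2\leq\|\zeta(g_k-g)\|^2+o(1)$. By \eqref{comm}, $\|\zeta g_k\|\leq\kappa\|\zeta w_k\|+o(1)$. Expanding the squares and using weak convergence, we get
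\[
(1-\kappa^2)\limsup_k\|\zeta w_k\|^2\leq\|\zeta w\|^2-\|\zeta g\|^2 .
\]
This gives the second claim. Since $\|\zeta w\|\leq\liminf_k\|\zeta w_k\|$, it also gives $\|\zeta g\|\leq\kappa\|\zeta w\|$ for every $\zeta$, which is the first claim.

\smallskip
(2) Using \eqref{key} for both pairs,
\begin{align*}
\big\langle\zeta(w_k-w),\zeta(j_k-j)\big\rangle&=\big\langle\zeta(g_k-g),(\cG^{(k)})^*[\zeta(j_k-j)]\big\rangle+o(1)\\
&=\big\langle\zeta(g_k-g),\zeta(v_k-v)\big\rangle+o(1).
\end{align*}
Expanding both sides gives the claim. \qed

\subsection{Proof of Lemma \ref{lem:Liou}}

We first show that $\nabla\varrho\in L^2_\loc$. Let $w$ and $g$ be the spatial difference quotients of $\varrho$ and $\tilde\beta(\varrho)$ with the same increment $z$, where $0<|z|\leq1$. Then $|g|\leq\kappa|w|$ and $(\partial_s-\Delta)w=-\Delta g$. For $\zeta\in C_c^\infty(\R^{1+d})$, the computation in \eqref{sigma} gives
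\[
\zeta w=\cG^{(\infty)}(\zeta g)+(1+\partial_s-\Delta)^{-1}\Big((\zeta+\partial_s\zeta)w-[\Delta,\zeta](w-g)\Big).
\]
The quotients $w$ and $g$ are locally bounded in $L^2_sH^{-1}_y$, uniformly in $z$. The commutator has order one, so the expression in parentheses is bounded in $L^2(\R;H^{-2}(\R^d))$. The resolvent maps this space into $L^2$. Hence $(1-\kappa)\|\zeta w\|\leq C$ uniformly in $z$, which proves that $\nabla\varrho\in L^2_\loc$.

By the chain rule, $\varrho$ is a weak solution of $\partial_s\varrho={\rm div}(a\nabla\varrho)$, with $a$ measurable and $1-\kappa\leq a\leq1+\kappa$. The De Giorgi--Nash--Moser theorem \cite[Chapter III]{LSU} provides $\delta>0$ and $C$, depending only on $d$ and $\kappa$, such that
\[
\mathop{\rm osc}_{Q_r}\varrho\leq C(r/R)^\delta\,\|\varrho\|_{Q_{2R}}\qquad(0<r\leq R).
\]
Letting $R\to\infty$ shows that $\varrho$ is constant. \qed

\end{document}
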